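\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{notation}[subsection]{Notation}
\numberwithin{equation}{subsection}

\def\calF{\mathcal{F}}
\def\calL{\mathcal{L}}
\def\calM{\mathcal{M}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Non-vanishing of Adjoint $\mathcal{L}$-Invariants for Almost All Modular Forms with Very Generic Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

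\begin{abstract}
Greenberg and Benois predict that the $\calL$-invariant of the adjoint representation of a modular form never vanishes. Let $p\geq 11$, let $N$ be prime to $p$, and let $\bar r$ be an irreducible mod $p$ Galois representation that is reducible and very generic at $p$. For the $p$-stabilized eigenforms of level $\Gamma_0(N)$ lifting $\bar r$, ordered by weight, we show that (1) the adjoint $\calL$-invariant is an explicit combination of three harmonic numbers, up to an error that is bounded in probability; (2) its valuation in weight $k$ is $-\log_p k+O(1)$ in probability; and (3) the prediction therefore holds for $100\%$ of these forms. Almost all of them are non-ordinary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$, a level $N$ prime to $p$, and an embedding $\bar\QQ\hookrightarrow\bar\QQ_p$. This paper establishes a density one form of the non-vanishing conjecture for adjoint $\calL$-invariants (Theorem \ref{thm:nonvanishing}), under a local hypothesis on the residual representation. It is deduced from an asymptotic formula for the invariants themselves (Theorem \ref{thm:formula}).

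A \emph{refined form} of weight $k$ is a pair $(f,\alpha)$, where $f$ is a newform of weight $k$, trivial character and level dividing $N$, and $\alpha$ is a root of $Z^2-a_p(f)Z+p^{k-1}$. Its \emph{slope} is $v(\alpha)$, where $v(p)=1$. Suppose that the two roots are distinct and that $v(\alpha)<k-1$. Then $(f,\alpha)$ lies in a Coleman family \cite{Co2}, whose $U_p$-eigenvalue is an analytic function $a$ of the weight with $a(k)=\alpha$. We put
\begin{equation}\label{eq:defL}
\calL(f,\alpha):=-2\,\frac{a'(k)}{a(k)}.
\end{equation}

\subsection{The non-vanishing conjecture}
The $p$-adic $L$-function of the adjoint representation of $f$ has a trivial zero. Greenberg \cite{Gr} in the ordinary case, and Benois \cite{Be} in general, used Galois cohomology to define the $\calL$-invariant that should appear in its derivative there. By Hida \cite{Hi} and Mok \cite{Mo}, this invariant is \eqref{eq:defL}, up to the sign convention. The cohomological definition requires the adjoint Selmer group to vanish, which holds for non-CM forms by \cite{NT2}. Our proofs use only \eqref{eq:defL}. The prediction that the trivial zero is simple includes the following statement.

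\begin{conjecture}[Greenberg, Benois]\label{conj}
$\calL(f,\alpha)\neq0$.
\end{conjecture}

Hida \cite{Hi} proved this for almost all members of an ordinary family, but the number of ordinary forms in each weight is bounded. On a component of the eigencurve where the $U_p$-eigenvalue is not constant, the zeros of its differential form a discrete set. This gives no density statement, since a fixed affinoid of the eigencurve contains $0\%$ of the refined forms.

For forms that are new at $p$, the right side of \eqref{eq:defL} is the $\calL$-invariant of the form itself. It is non-zero for elliptic curves over $\QQ$ by \cite{BDGP}. Under the hypothesis on $\bar r$ made below, An \cite{An} computes its valuation for all but $O(\log k)$ of the $p$-new forms of weight $k$. The forms treated here are old at $p$.

\subsection{Hypotheses and main results}
From now on $p\geq11$. Let $\bar r:\Gal(\bar\QQ/\QQ)\to\GL_2(\bar\FF_p)$ be an irreducible representation that arises from level $\Gamma_0(Np)$. We assume that it is \emph{reducible and very generic at $p$}. This means that its restriction to a decomposition group at $p$ is reducible, and that on inertia it has the shape
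\[
\begin{pmatrix}\omega^{a+b+1}&*\\0&\omega^b\end{pmatrix},\qquad 2\leq a\leq p-5,
\]
where $\omega$ is the mod $p$ cyclotomic character. There is an integer $m\geq1$ such that
\[
\dim S_k(\Gamma_0(Np))_{\bar r}=\frac{2mk}{p-1}+O(1)
\]
for $k$ in the class modulo $p-1$ determined by $\det\bar r$. We put no condition on $m$.

Let $\calF(K)$ be the set of refined forms of weight at most $K$ with residual representation $\bar r$. It has $\asymp K^2$ elements. A form for which \eqref{eq:defL} is undefined counts as an exception in the theorems below.

\begin{theorem}[Non-vanishing]\label{thm:nonvanishing}
For every $\epsilon>0$ there is a constant $C$ such that, for all large $K$, all but $\epsilon\,\#\calF(K)$ of the forms in $\calF(K)$ satisfy
\[
\bigl|\,v(\calL(f,\alpha))+\log_pk\,\bigr|\leq C,
\]
where $k$ is the weight of $f$. In particular, the proportion of forms in $\calF(K)$ for which Conjecture \ref{conj} holds tends to $1$.
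\end{theorem}

For real numbers $t,x,i$, define rational numbers
\[
H(t):=\sum_{1\leq r\leq|t|}\frac1r,\qquad
\Phi(x,i):=H\Bigl(x-\frac{p+1}{2}\,i\Bigr)+H\Bigl(x-\frac{p+1}{2p}\,i\Bigr)-2H(x-i).
\]
Let $\iota(f,\alpha)$ be $1/m$ times the dimension of the part of $S_k(\Gamma_0(Np))_{\bar r}$ of slope less than $v(\alpha)$.

\begin{theorem}[Asymptotic formula]\label{thm:formula}
For every $\epsilon>0$ there is a constant $C$ such that, for all large $K$, all but $\epsilon\,\#\calF(K)$ of the forms in $\calF(K)$ satisfy
\[
v\left(\calL(f,\alpha)-\frac{2}{p-1}\,\Phi\Bigl(\frac{k}{p-1},\,\iota(f,\alpha)\Bigr)\right)\geq-C.
\]
\end{theorem}

\begin{remark}
Both refinements of each newform are counted. Together with An's result for $p$-new forms, Theorem \ref{thm:nonvanishing} covers $100\%$ of all eigenforms in the spaces $S_k(\Gamma_0(Np))_{\bar r}$. We do not prove Conjecture \ref{conj} for every form, and the argument gives no rate of convergence.
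\end{remark}

\subsection{Main input: the ghost theorem}
The ghost conjecture of Bergdall and Pollack \cite{BP} describes all $U_p$-slopes by one explicit power series. Liu, Truong, Xiao and Zhao \cite{LTXZ1,LTXZ2} proved it for the representations $\bar r$ above. Our hypotheses on $p$ and $\bar r$ enter only through their results, recalled in \S\ref{sec:ghost}. Wang \cite{Wa} has extended the ghost theorem to some non-generic cases, which we do not pursue.

\subsection{Overview of the proof}
The ghost theorem gives the valuation of $a$, whereas \eqref{eq:defL} involves its derivative. As in An's treatment of $p$-new forms \cite{An}, the derivative can be recovered from valuations on a region much larger than the disc where the slope is constant.

Our regions are discs with many small holes, one at each zero of the relevant ghost coefficients (\S\ref{sec:windows}). Suppose that $a$ extends to such a perforated disc. Then $a$ is a ratio of ghost coefficients times a function of constant absolute value. The logarithmic derivative of the ratio is a harmonic sum, and that of the other factor is bounded (\S\ref{sec:derivative}). The harmonic sum is usually $p$-adically large (\S\ref{sec:harmonic}).

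The main difficulty is that $a$ need not extend. Each slope occurs at least $m$ times, and the ghost slopes can themselves repeat (see \cite{BBL} for estimates of how often). The corresponding sheets of the eigencurve may ramify, and slopes do not detect this. We control the ramification through the discriminant of a Hecke operator away from $p$.

This discriminant is a bounded function, and it takes the same value at the two refinements of a newform. A branch of large slope therefore inherits, at one point, a lower bound from a \emph{fixed} branch of small slope (\S\ref{sec:separation}). A random walk on the tree of discs spreads the bound from that point to most integer weights (\S\ref{sec:analytic}). Passing between branches through the two refinements is the mechanism of the infinite fern of Gouv\^ea and Mazur \cite{GM}. Newton and Thorne \cite{NT1} use it to propagate automorphy.

\subsection*{Notation and conventions}
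Points of rigid spaces are $\CC_p$-points, and $|z|=p^{-v(z)}$ for $z\in\CC_p$. Bars around indices, differences of indices and real variables denote the usual absolute value. An \emph{eigensystem} is a system of eigenvalues of the operators $T_\ell$, $\ell\nmid Np$. On overconvergent eigenforms these eigenvalues are $p$-adically integral. Implied constants depend only on $p$, $N$ and $\bar r$, unless a subscript says otherwise.

\section{Recollections on ghost series}\label{sec:ghost}

This section restates the results of \cite{LTXZ1,LTXZ2} in a coordinate suited to our purpose.

\subsection{The coordinate $x$}
The ghost series of $\bar r$ is built from integers $d_k^{\mathrm{Iw}}$ and $d_k^{\mathrm{ur}}$, defined in \cite[\S4]{LTXZ1} for $k$ in one class modulo $p-1$. The integer $x=\frac12d_k^{\mathrm{Iw}}$ increases by $1$ when $k$ increases by $p-1$. So we may write
\[
k=k(x)=k_*+(p-1)x
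\]
with $k_*$ fixed. The function $u(x):=d^{\mathrm{ur}}_{k(x)}$ satisfies $u(x)=\frac{2x}{p+1}+O(1)$.

We now let $x$ range over the closed unit disc of $\CC_p$. Let $S_x^\dagger$ be the $\bar r$-part of the space of overconvergent forms of tame level $\Gamma_0(N)$ and weight $k(x)$, in the component of weight space containing the above integer weights. The usual coordinate $w=\exp(p(k-2))-1$ satisfies $v(w(x)-w(x'))=1+v(x-x')$. Hence the ghost coefficients have the same valuations as the polynomials
\[
g_n(x):=\prod_{j\geq1}\bigl(p(x-j)\bigr)^{m_n(j)},\qquad m_n(j):=\max\{0,\ j-u(j)-|n-j|\}.
\]
Let $s_1(x)\leq s_2(x)\leq\cdots$ be the slopes of the Newton polygon of $\sum_{n\geq0}g_n(x)t^n$. We call $n$ a \emph{vertex at $x$} if $s_n(x)<s_{n+1}(x)$.

We have $v(g_n(x))\geq\deg g_n$, and $\deg g_n$ grows quadratically. So we can fix $n_{\min}\geq1$ such that $s_n(x)>0$ for all $n\geq n_{\min}$ and all $x$.

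\begin{theorem}[{\cite[Theorem 1.3]{LTXZ2}}]\label{thm:ghost}
The positive slopes of $U_p$ on $S_x^\dagger$ are the positive terms of the sequence $(s_i(x))_{i\geq1}$, each repeated $m$ times.
\end{theorem}

The slope zero part of $S^\dagger_x$ has constant dimension, by Hida theory.

\begin{proposition}\label{prop:ghostfacts}
\leavevmode
\begin{enumerate}
\item Let $x$ be a large integer and $k=k(x)$. Then $u(x)$ and $2x-u(x)$ are vertices at $x$, and the slopes between them equal $\frac{k-2}{2}$. Moreover $s_i(x)+s_{2x+1-i}(x)=k-1$ for $1\leq i\leq u(x)$.
\item If $v(x-j)\leq|n-j|$ for every $j$ with $m_n(j)>0$, then $n$ is a vertex at $x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is contained in \cite[Proposition 4.18]{LTXZ1}.

For (2), we use \cite[Theorem 5.19]{LTXZ1}. It says that $n$ fails to be a vertex only if, for some $j$ with $m_n(j)>0$,
\[
1+v(x-j)\geq\Delta_{l+1}-\Delta_l,\qquad l=|n-j|.
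\]
Here $(\Delta_l)$ is the lower convex hull of a finite sequence $(\Delta'_l)$ attached to $j$. By \cite[Lemma 5.2]{LTXZ1}, $\Delta'_{i+1}-\Delta'_i\geq\frac32+\frac{p-1}{2}i$ for $i\geq0$. If $b$ is the first vertex of the hull with $b>l$, then
\[
\Delta_{l+1}-\Delta_l=\frac{\Delta_b-\Delta_l}{b-l}\geq\frac{\Delta'_b-\Delta'_l}{b-l}\geq\frac32+\frac{p-1}{2}\,l>1+l.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:old}
Let $x$ be a large integer and $k=k(x)$.
\begin{enumerate}
\item The $p$-old part of $S_k(\Gamma_0(Np))_{\bar r}$ has dimension $2m\,u(x)+O(1)$.
\item Let $n_{\min}\leq n<n'\leq u(x)$. Then
\[
[s_{n+1}(x),s_{n'}(x)]\subset(0,\tfrac{k-2}{2}),\qquad [s_{2x-n'+1}(x),s_{2x-n}(x)]\subset(\tfrac k2,k-1).
\]
The parts of $S^\dagger_x$ with slopes in these two closed intervals are classical and $p$-old. They carry the same eigensystems with the same multiplicities.
\end{enumerate}
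\end{lemma}

\begin{proof}
The part of slope less than $k-1$ is classical \cite{Co1}, and $p$-new forms have slope $\frac{k-2}{2}$. Exchanging the two refinements preserves eigensystems and sends the slope $h$ to $k-1-h$. By Proposition \ref{prop:ghostfacts}(1), the two intervals in (2) lie where stated and are exchanged by this reflection. This proves (2).

The same proposition shows that no slope lies in $(\frac{k-2}{2},\frac k2]$. So every newform of level dividing $N$ has exactly one refinement of slope less than $\frac{k-2}{2}$. There are $m\,u(x)+O(1)$ such slopes, which gives (1).
\end{proof}

\section{Windows of slopes over perforated discs}\label{sec:windows}

We cut the slope sequence into windows of bounded length, and realize each window as a vector bundle on a perforated disc.

\begin{notation}\label{not:e}
Fix a large integer $e\geq3$ and put
\[
P:=p^e,\qquad q:=\frac{p^{e-1}-1}{2},\qquad \eta:=P\,p^{-q/4}.
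\]
Then $q>4e$, and $\eta\to0$ as $e\to\infty$. Implied constants without a subscript never depend on $e$.
\end{notation}

\begin{definition}\label{def:window}
A \emph{window} is a pair $(n,\sigma)$ with $n\geq n_{\min}$ and $\sigma=\pm1$. An integer $x$ is \emph{adapted} to it if $2(x-n)\equiv\sigma\pmod P$. We attach to the window the closed disc
\[
B:=\{x:\ v(2(x-n)-\sigma)\geq e-1\}
\]
and the finite set $J$ of integers $j\in B$ such that $m_i(j)>0$ for some $i\in[n,n+P]$. For $j\in J$, let $\rho_j:=\min\{|n-j|,|n+P-j|\}$. For $\theta\in\{1,\frac12,\frac14\}$, put
\[
\Omega^\theta:=\{x\in B:\ v(x-j)\leq\theta\rho_j\text{ for all }j\in J\}.
\]
We write $\Omega=\Omega^1$, so that $\Omega^{1/4}\subset\Omega^{1/2}\subset\Omega$. We append $(n,\sigma)$ when the window has to be named.
\end{definition}

If $j\in B$ is an integer, then $2(j-n)-\sigma$ and $2(j-n-P)-\sigma$ are odd multiples of $p^{e-1}$. Hence $\rho_j\geq q$. In particular $\Omega^\theta$ is a closed disc minus finitely many smaller open discs, and so it is a connected affinoid. Each value of $\rho_j$ is taken at most four times, so
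\begin{equation}\label{eq:holes}
\sum_{j\in J}p^{-\theta\rho_j}=O(p^{-\theta q}).
\end{equation}
All elements of $J$ are $O(n+P)$.

\begin{lemma}\label{lem:vertices}
Both $n$ and $n+P$ are vertices at every point of $\Omega(n,\sigma)$.
\end{lemma}

\begin{proof}
We check the condition of Proposition \ref{prop:ghostfacts}(2) for $n$. For $j\in B$ it holds by the definition of $\Omega$. For $j\notin B$ and $x\in B$ we have
\[
v(x-j)=v(2(j-n)-\sigma)\leq\log_p(2|n-j|+1)\leq|n-j|.
\]
Replacing $n$ by $n+P$ does not change $B$, so the same argument applies to $n+P$.
\end{proof}

\begin{proposition}\label{prop:bundle}
There is a vector bundle $\calM=\calM(n,\sigma)$ of rank $mP$ on $\Omega$, with commuting actions of $U_p$ and the $T_\ell$, whose fibre at $x$ is the part of $S^\dagger_x$ with slopes in $[s_{n+1}(x),s_{n+P}(x)]$.
\end{proposition}

\begin{proof}
We first show that $s_{n+1}-s_n$ has a positive lower bound on $\Omega$. Since $n$ is a vertex, $s_{n+1}-s_n$ is the minimum over $i<n<l$ of
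\[
\frac{v(g_l/g_n)}{l-n}+\frac{v(g_i/g_n)}{n-i}.
\]
The function $g_n$ is invertible on $\Omega$, so each such expression is a positive multiple of the valuation of an analytic function. It is positive at every point, hence has a positive minimum by the maximum principle. It also tends to infinity uniformly with $l$. This gives the lower bound.

The function $s_n$ is bounded on $\Omega$. Therefore $\Omega$ is covered by finitely many sets $\{s_n\leq r_1,\ s_{n+1}\geq r_2\}$ with rational $r_1<r_2$. Each is cut out by finitely many upper bounds on the $|g_i/g_n|$, so it is an affinoid. On it, Theorem \ref{thm:ghost} shows that $U_p$ has no slope in $(r_1,r_2)$ and a constant number of slopes at most $r_1$. Weierstrass preparation and Riesz theory \cite[\S\S3--4]{Bu} then give a Hecke stable projective direct summand whose fibres are the parts of slope at most $s_n(x)$.

These summands are canonical, so they glue to a bundle $\calM_{\leq n}$ on $\Omega$. Construct $\calM_{\leq n+P}$ in the same way, and put $\calM=\calM_{\leq n+P}/\calM_{\leq n}$.
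\end{proof}

A similar bundle for the $p$-new slopes, over a disc, is constructed in \cite{An}.

\section{Bounded functions on perforated discs}\label{sec:analytic}

This section is purely analytic. We prove a Lipschitz bound, and then show that a bounded function that is not small at one integer is not small at most integers.

\begin{lemma}\label{lem:lipschitz}
Let $Y$ be a closed disc of radius $R\leq1$ minus finitely many open subdiscs, with centres $z_j$ and radii $r_j$. Assume that all radii lie in $p^{\QQ}$. Let $\varphi$ be analytic on $Y$ with $|\varphi|\leq1$. If $x,x'\in Y$ are at distance at least $r_j^{1/2}$ from each $z_j$, then
\[
|\varphi(x)-\varphi(x')|\leq R^{-1}|x-x'|\qquad\text{and}\qquad|\varphi'(x)|\leq R^{-1}.
\]
\end{lemma}

\begin{proof}
Discard any hole contained in another one. The Mittag-Leffler decomposition \cite[\S2.2]{FvdP} reads
\begin{equation}\label{eq:ML}
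\varphi=\varphi_0+\sum_j\sum_{s\geq1}c_{j,s}\,y_j^s,\qquad y_j=\frac{\pi_j}{x-z_j},\quad|\pi_j|=r_j,
\end{equation}
where $|c_{j,s}|\leq1$, and $\varphi_0$ is analytic and bounded by $1$ on the whole disc. The function $\varphi_0$ satisfies both bounds. For the other terms, $|y_j|\leq1$ on $Y$, and
\[
|y_j(x)-y_j(x')|=\frac{r_j\,|x-x'|}{|x-z_j|\,|x'-z_j|}\leq|x-x'|,\qquad|y_j'(x)|\leq1.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:spread}
For every integer $A_0\geq0$ there is an integer $A$, depending only on $p$, $e$ and $A_0$, with the following property. Take any window, and let $\varphi$ be analytic on $\Omega$ with $|\varphi|\leq1$. Suppose that $v(\varphi(x_1))\leq A_0$ for some adapted integer $x_1\in\Omega^{1/2}$. Then the adapted integers $x\in\Omega^{1/2}$ with $v(\varphi(x))\geq A$ lie in $O(\eta\,p^A)$ residue classes modulo $p^{A+e}$.
\end{proposition}

\begin{proof}
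Consider the $(p+1)$-regular tree whose nodes of \emph{level} $d$ are the discs
\[
[y,d]:=\{x\in\CC_p:\ v(x-y)\geq d\},\qquad y\in\QQ_p,\ d\in\ZZ.
\]
Each node has one parent and $p$ children. The adapted integers lie in a single node $\xi$ of level $e$, whose parent is $B$.

If a node $\zeta\subset B$ is not contained in a hole of $\Omega$, let $V(\zeta)$ be the Gauss valuation of $\varphi$ at $\zeta$. This is the value of $v(\varphi)$ on $\zeta$ outside finitely many residue discs, and $0\leq V(\zeta)<\infty$. Call a node $\zeta\subset\xi$ \emph{free} if it is not contained in a hole of $\Omega^{1/2}$. The node $\xi$ is free. Since $\rho_j-1\geq\rho_j/2$, the function $V$ is defined at all neighbours of a free node.

\emph{Step 1: $V$ is superharmonic.} We claim that for free $\zeta$,
\begin{equation}\label{eq:super}
(p+1)V(\zeta)\geq\sum_{\zeta'\text{ adjacent to }\zeta}V(\zeta').
\end{equation}
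The partial sums of \eqref{eq:ML} converge uniformly on $\Omega$. So it suffices to treat rational functions whose finite poles are integers.

The Gauss valuation of $x-z$ at $\zeta=[y,d]$ is $\min\{d,t\}$, where $t=v(y-z)$. For this function, the left side of \eqref{eq:super} minus the right side equals $0$ if $t\leq d-1$, and equals $t-d+1$ if $d-1<t<d$. If $t\geq d$, it lies in $[0,1]$, and it vanishes when $z$ belongs to a child of $\zeta$. Thus it is always non-negative, and it is zero for $z\in\ZZ$. Summing over zeros and poles proves \eqref{eq:super}.

\emph{Step 2: a bound at $\xi$.} By Lemma \ref{lem:lipschitz},
\begin{equation}\label{eq:lip}
v(\varphi(x)-\varphi(x'))\geq v(x-x')-e+1\qquad(x,x'\in\Omega^{1/2}).
\end{equation}
Hence $V([x_1,A_0+e])=v(\varphi(x_1))\leq A_0$. The nodes between $[x_1,A_0+e]$ and $\xi$ contain $x_1$, so they are free. By \eqref{eq:super} and $V\geq0$, passing to the parent multiplies $V$ by at most $p+1$. Therefore
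\[
V(\xi)\leq A_1:=(p+1)^{A_0}A_0.
\]

\emph{Step 3: a random walk.} Choose an integer $A\geq\max\{1,A_1/\eta\}$. There are $p^A$ nodes of level $A+e$ inside $\xi$. Let $E$ be the set of those that are free and have $V\geq A$. By \eqref{eq:lip}, every adapted integer $x\in\Omega^{1/2}$ with $v(\varphi(x))\geq A$ lies in a node of $E$.

Run the simple random walk from $\xi$ until it reaches level $e-1$ or level $A+e$. It ends at level $A+e$ with probability at least $1-\frac1p\geq\frac12$, and in that case its endpoint is uniformly distributed.

A walk on this tree visits a given node at distance $D$ from its start with probability at most $p^{-D}$. To meet a non-free node inside $\xi$, it must visit $[j,\lfloor\rho_j/2\rfloor+1]$ for some $j\in J$. By \eqref{eq:holes}, the probability of this is at most $\sum_jp^{e-\rho_j/2}=O(\eta)$.

Now stop the walk also at the first non-free node. By \eqref{eq:super}, the values of $V$ along the stopped walk form a non-negative supermartingale. Hence
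\[
A\left(\frac{\#E}{2p^A}-O(\eta)\right)\leq V(\xi)\leq A_1,
\]
and so $\#E=O(\eta\,p^A)$.
\end{proof}

\section{Separation of eigensystems in a window}\label{sec:separation}

We show that, at most integer weights, the eigensystems in a window are not highly congruent to each other.

\subsection{Discriminants}\label{subsec:disc}
The \emph{type} of a window $(n,\sigma)$ is the pair $(n\bmod2P,\sigma)$. Its \emph{dual type} is $(n+\sigma\bmod2P,-\sigma)$. Duality is an involution on the $4P$ types.

Fix a pair of dual types. Let $\nu\leq mP$ be the largest number of distinct eigensystems in a fibre $\calM(n,\sigma)_x$, over all windows of these two types and all $x\in\Omega(n,\sigma)$. Choose a fibre where $\nu$ is attained, and a $\ZZ$-linear combination $T$ of the $T_\ell$ that has $\nu$ distinct eigenvalues on that fibre. For every window of either type, put
\[
D=D_{n,\sigma}:=\det\Bigl(\Tr\bigl(T^{i+j}\mid\calM(n,\sigma)\bigr)\Bigr)_{0\leq i,j<\nu}.
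\]
This is an analytic function on $\Omega(n,\sigma)$ with $|D|\leq1$.

If $T$ has fewer than $\nu$ distinct eigenvalues at $x$, then $D(x)=0$. Otherwise it has exactly $\nu$ eigenvalues $t_i$, with multiplicities $r_i$, and
\begin{equation}\label{eq:disc}
D(x)=\prod_ir_i\cdot\prod_{i<j}(t_i-t_j)^2.
\end{equation}
In that case $T$ separates the eigensystems of the fibre, by the maximality of $\nu$. We make these choices once for each pair of dual types.

\begin{proposition}\label{prop:anchor}
Let $e$ be sufficiently large. There is an integer $A_0$ such that, for all large $X$, all but $O(\eta X)$ windows with $n\leq2X$ have an adapted integer $x_1\in\Omega^{1/2}$ with $v(D(x_1))\leq A_0$.
\end{proposition}

\begin{proof}
Fix a pair of dual types. By construction, one of them contains a window $(n_0,-\sigma)$ whose discriminant $D_0$ is not identically zero. Let $(n,\sigma)$ run through the windows of the other type with $n\leq2X$. Then $n_0\equiv n+\sigma\pmod{2P}$, so
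\[
x_1:=\frac{n+n_0+P}{2}
\]
is an integer adapted to both windows.

Discard the boundedly many $n$ for which $u(x_1)<n_0+P$, or for which $x_1$ is too small for Lemma \ref{lem:old}. For the others, $n\geq2x_1-u(x_1)$. Hence $m_i(x_1)=0$ for all $i\in[n_0,n_0+P]\cup[n,n+P]$, and $x_1$ belongs to the set $J$ of neither window.

We next count the $n$ with $x_1\notin\Omega^{1/2}(n,\sigma)$. Write $j\in J(n,\sigma)$ as $j=n+l$. Then $\rho_j=\min\{|l|,|l-P|\}\geq q$ depends only on $l$. The number
\[
x_1-j=\frac{n_0+P-n}{2}-l
\]
is a non-zero integer of size $O(X)$, and for fixed $l$ it determines $n$. So its valuation exceeds $\rho_j/2$ for only $O(Xp^{-\rho_j/2})$ values of $n$. Summing over $l$ gives $O(Xp^{-q/2})$ values. The same count, with $j\in J(n_0,-\sigma)$ fixed, bounds the number of $n$ with $x_1\notin\Omega^{1/2}(n_0,-\sigma)$.

The function $D_0$ is a non-zero polynomial times a unit on a fixed affinoid. So the set where $v(D_0)>A_0$ is covered by a bounded number of discs, whose radii tend to $0$ as $A_0\to\infty$. We can therefore choose $A_0$ so that, for large $X$, at most $Xp^{-q/2}$ of the points $x_1$ lie in this set.

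For each remaining $n$, we have $n=2x_1-(n_0+P)$. By Lemma \ref{lem:old}(2), the fibres of the two windows at $x_1$ carry the same eigensystems with the same multiplicities. Hence
\[
D_{n,\sigma}(x_1)=D_0(x_1),
\]
and this has valuation at most $A_0$.

This proves the assertion for one type, with $O(Xp^{-q/2})$ exceptions. That type has about $X/P$ windows with $n\leq2X$. Since $Pp^{-q/2}$ is small for large $e$, at least one of them has $D\neq0$. Using it in place of $(n_0,-\sigma)$ proves the assertion for the other type. Summing over the $4P$ types gives $O(XPp^{-q/2})=O(\eta X)$ exceptions.
\end{proof}

\begin{corollary}\label{cor:separation}
Let $e$ be sufficiently large. There is an integer $A$ such that, for all large $X$, there are only $O(\eta X^2/P)$ pairs of integers $(x,n)$ satisfying
\[
1\leq x\leq X,\quad n_{\min}\leq n\leq2X,\quad x\text{ adapted to }(n,1),\quad x\in\Omega^{1/2}(n,1),\quad v(D_{n,1}(x))\geq A.
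\]
\end{corollary}

\begin{proof}
Each of the $O(\eta X)$ exceptional windows of Proposition \ref{prop:anchor} has $O(X/P)$ adapted integers up to $X$. Each other window contributes $O(\eta X/P)$ pairs, by Proposition \ref{prop:spread} applied to $\varphi=D_{n,1}$.
\end{proof}

\section{The logarithmic derivative of the $U_p$-eigenvalue}\label{sec:derivative}

From here on all windows have $\sigma=1$. We compute $\calL(f,\alpha)$ for the forms in a window whose eigensystems are well separated.

\subsection{Ratios of ghost coefficients}
The difference $m_i(j)-m_{i-1}(j)$ is $1$ if $u(j)<i\leq j$, is $-1$ if $j<i\leq2j-u(j)$, and is $0$ otherwise. Put
\[
\chi_n(j):=\begin{cases}1&\text{if }n<j<\frac{p+1}{2}n,\\[2pt]-1&\text{if }\frac{p+1}{2p}n<j<n,\\[2pt]0&\text{otherwise.}\end{cases}
\]
Call an integer $j$ \emph{special for $n$} if it lies within $C_1P$ of one of the three numbers $\frac{p+1}{2p}n$, $n$, $\frac{p+1}{2}n$. Since $u(j)=\frac{2j}{p+1}+O(1)$, we can fix $C_1\geq4p$, independent of $e$, such that
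\begin{equation}\label{eq:chi}
m_i(j)-m_{i-1}(j)=\chi_n(j)\qquad\text{for }n<i\leq n+P\text{ and non-special }j\geq1.
\end{equation}

\begin{definition}\label{def:good}
A pair of integers $(x,n)$ is \emph{old} if $x$ is large enough for Lemma \ref{lem:old}, $x$ is adapted to $(n,1)$, and $[n,n+P]$ is contained in $[n_{\min},u(x)]$ or in $[2x-u(x),2x-n_{\min}]$. An old pair is \emph{$A$-good} if moreover
\begin{enumerate}
\item $x\in\Omega^{1/4}(n,1)$;
\item $v(D_{n,1}(x))<A$;
\item $v(x-j)<A$ for every $j$ that is special for $n$.
\end{enumerate}
\end{definition}

For an old pair we have $m_i(x)=0$ for all $i\in[n,n+P]$. For an $A$-good pair, Lemma \ref{lem:old} shows that the eigenvalue systems of $U_p$ and the $T_\ell$ on $\calM(n,1)_x$ are those of refined forms for which \eqref{eq:defL} is defined. We say that these forms \emph{belong to} $(x,n)$. At most one refinement of a given newform belongs to $(x,n)$.

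\begin{lemma}\label{lem:count}
Let $e$ be sufficiently large. There is an integer $A$ such that, for all large $X$, only $O(\eta X^2/P)$ old pairs with $x\leq X$ fail to be $A$-good.
\end{lemma}

\begin{proof}
Fix $n\leq2X$. If (1) fails, then for some $j\in J$ the integer $x-j$ is non-zero, is $O(X)$, and has valuation greater than $\rho_j/4$. By \eqref{eq:holes} this happens for $O(Xp^{-q/4})=O(\eta X/P)$ values of $x$.

Condition (3) fails for $O(P(Xp^{-A}+1))$ values of $x$. This is $O(\eta X/P)$ once $A$ and then $X$ are large.

Now sum over $n$, and use Corollary \ref{cor:separation} for condition (2). That corollary remains true when $A$ is increased.
\end{proof}

\begin{proposition}\label{prop:derivative}
There is a constant $C$, depending only on $p$, $m$, $e$ and $A$, with the following property. Let $(f,\alpha)$ belong to an $A$-good pair $(x_0,n)$. Then for all real $x',i'$ with $|x'-x_0|\leq2P$ and $|i'-n|\leq2P$,
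\[
v\Bigl(\calL(f,\alpha)-\frac{2}{p-1}\Phi(x',i')\Bigr)\geq-C.
\]
\end{proposition}

\begin{proof}
Put $A':=2(mP)^2A+e$ and
\[
W:=\{x\in\Omega^{1/2}:\ v(x-x_0)\geq A'\}.
\]
This is again a closed disc minus finitely many open subdiscs, and it contains $x_0$. The number of holes may be large, but the radius does not depend on $(x_0,n)$.

\emph{Step 1: splitting off the form.} Let $Q(x,Z)$ be the characteristic polynomial of $T$ on $\calM$. Its coefficients are bounded by $1$ on $\Omega$. By Lemma \ref{lem:lipschitz}, $Q(x,Z)\equiv Q(x_0,Z)\pmod{p^{A'-e+1}}$ on $W$.

Let $t$ be the eigenvalue of $T$ on $f$, and write $Q(x_0,Z)=(Z-t)^rQ_1(Z)$ with $Q_1(t)\neq0$. By \eqref{eq:disc}, distinct roots of $Q(x_0,Z)$ differ by elements of valuation less than $A$. So the resultant of the two factors has valuation at most $(mP)^2A$. By Hensel's lemma, the factorization lifts to a coprime factorization of $Q$ over $W$.

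We obtain a Hecke stable decomposition $\calM|_W=\calM_0\oplus\calM_1$. Here $\calM_0$ has rank $r\leq mP$, and its fibre at $x_0$ is the generalized $t$-eigenspace. Since $T$ separates eigensystems at $x_0$, this fibre carries only the eigensystem of $f$. Hence $\alpha$ is the only eigenvalue of $U_p$ on it. Put $\delta:=\det(U_p\mid\calM_0)$.

\emph{Step 2: $\delta=a^r$ near $x_0$.} Here $a$ is the $U_p$-eigenvalue of the Coleman family through $(f,\alpha)$, viewed as a function of $x$.

For $x$ in a small enough disc around $x_0$, the eigenvalues of $T$ on $\calM_x$ form $\nu$ non-empty clusters, one near each root of $Q(x_0,Z)$. There are at most $\nu$ eigensystems in total. So $\calM_{0,x}$ carries a single eigensystem. Shrinking the disc, we may assume that all its slopes equal $v(\alpha)$.

If $x$ is a sufficiently large integer in this disc, then $v(\alpha)<\frac{k(x)-2}{2}$, so $\calM_{0,x}$ is classical and $p$-old. By strong multiplicity one, $U_p$ has a single eigenvalue on it, namely the root of smaller valuation of one Hecke polynomial. This holds for infinitely many $x$. Hence the characteristic polynomial of $U_p$ on $\calM_0$ is the $r$-th power of a linear polynomial on the whole small disc. By continuity, the Coleman family occurs in $\calM_0$ near $x_0$. The claim follows.

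\emph{Step 3: comparison with the ghost series.} Put
\[
G(x):=\prod_{j\text{ not special}}(x-j)^{\chi_n(j)}.
\]
None of $g_n,\dots,g_{n+P}$ vanishes on $\Omega$, and by \eqref{eq:chi} the function $G$ is invertible there. For special $j$, condition (3) of Definition \ref{def:good} shows that $v(x-j)$ is constant on $W$. So by \eqref{eq:chi}, the function
\[
v\bigl(g_i(x)/g_{i-1}(x)\bigr)-v(G(x))
\]
is constant on $W$ for each $n<i\leq n+P$.

Since $n$ and $n+P$ are vertices, the slopes $s_{n+1},\dots,s_{n+P}$ are those of the lower convex hull of the points $(i,v(g_i))$ with $n\leq i\leq n+P$. Hence each $s_i-v(G)$ is constant on $W$. The eigenvalues of $U_p$ on $\calM_0$ have valuations among these $s_i$. It follows that $v(\delta/G^r)$ takes only finitely many values on $W$. As $W$ is connected, it is constant.

Apply Lemma \ref{lem:lipschitz} on $W$ to a constant multiple of $\delta/G^r$ of absolute value $1$. The holes of $W$ have radii $p^{-\rho_j/2}$ and $x_0\in\Omega^{1/4}$, so the lemma applies at $x_0$. With Step 2, it gives
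\begin{equation}\label{eq:dlog}
v\left(\frac1a\frac{da}{dx}(x_0)-\sum_{j\text{ not special}}\frac{\chi_n(j)}{x_0-j}\right)\geq-A'-v(r).
\end{equation}

\emph{Step 4: harmonic numbers.} By condition (3), $x_0$ is not special. So \eqref{eq:chi} gives $\chi_n(x_0)=0$, and $x_0$ lies at distance more than $C_1P$ from the interval $[\frac{p+1}{2p}n,\frac{p+1}{2}n]$. Write
\[
H_1=H\bigl(x'-\tfrac{p+1}{2}i'\bigr),\qquad H_2=H(x'-i'),\qquad H_3=H\bigl(x'-\tfrac{p+1}{2p}i'\bigr).
\]
Work modulo integer multiples of the numbers $1/(x_0-j)$ with $j$ special, all of which have valuation greater than $-A$. On whichever side of the interval $x_0$ lies, we have
\[
\sum_{\chi_n(j)=1}\frac{1}{x_0-j}\equiv H_2-H_1,\qquad\sum_{\chi_n(j)=-1}\frac{1}{x_0-j}\equiv H_3-H_2.
\]
So the sum in \eqref{eq:dlog} is congruent to $2H_2-H_1-H_3=-\Phi(x',i')$. Since $\frac{d}{dk}=\frac{1}{p-1}\frac{d}{dx}$, the proposition follows with $C=A'+\log_p(mP)$.
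\end{proof}

\section{Valuations of harmonic sums and proofs of the main results}\label{sec:harmonic}

It remains to rule out frequent cancellation among the three harmonic numbers in $\Phi$.

\begin{proposition}\label{prop:harmonic}
Consider the pairs of integers $(x,n)$ with $0\leq n\leq2x\leq2X$ and $x\notin[\frac{p+1}{2p}n,\frac{p+1}{2}n]$. All of them satisfy $v(\Phi(x,n))\geq-\log_pX-1$. For every $\epsilon>0$ there is an integer $s$ such that, for all large $X$, all but $\epsilon X^2$ of them satisfy
\[
v(\Phi(x,n))\leq-\log_pX+s.
\]
\end{proposition}

\begin{proof}
The three arguments of $H$ have absolute value at most $pX$, which gives the lower bound.

For real $t\geq0$ and an integer $s\geq0$, put $h_s(t):=p^sH(p^st)$. The difference $h_{s+1}(t)-h_s(t)$ is a sum of terms $p^{s+1}/r$ with $p\nmid r$, so it lies in $p^{s+1}\ZZ_p$. On the polygon
\[
R:=\{(b,c)\in[0,1]^2:\ (p+1)b-pc\geq0\}
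\]
define
\[
F_s(b,c):=h_s((p+1)b-pc)+h_s(c)-2h_s(b),\qquad Z_s:=\{(b,c)\in R:\ v(F_s(b,c))>s\}.
\]
Each $Z_s$ is a finite union of polygonal cells, and $Z_{s+1}\subset Z_s$.

We claim that the area of $Z_s$ tends to $0$. If not, then $Z=\bigcap_sZ_s$ has a Lebesgue density point in the interior of $R$. For large $s$, choose $(b_0,c_0)$ within $2p^{-s}$ of this point in each coordinate, with
\[
p^sb_0\in\ZZ\smallsetminus p\ZZ,\qquad p^sc_0\in\tfrac12+\ZZ.
\]
Then $p^s((p+1)b_0-pc_0)\in\frac12+\ZZ$ as well. Consider the square $|b-b_0|,|c-c_0|<p^{-s}/(5p)$. The first two terms of $F_s$ are constant on it. The term $h_s(b)$ is constant on each side of the line $b=b_0$, and it jumps there by $1/b_0$, which has valuation exactly $s$. So one half of the square misses $Z_s$. This holds at every small scale, which contradicts density one. The claim follows.

Now choose $E$ with $p^{E-1}<X\leq p^E$, and send $(x,n)$ to
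\[
(b,c)=p^{-E}\Bigl(|x-n|,\ \bigl|x-\tfrac{p+1}{2p}n\bigr|\Bigr).
\]
We have the identity
\[
x-\tfrac{p+1}{2}n=(p+1)(x-n)-p\bigl(x-\tfrac{p+1}{2p}n\bigr),
\]
and the three linear forms have the same sign for the pairs considered. Hence $(b,c)\in R$ and $p^E\Phi(x,n)=F_E(b,c)$. If $E\geq s$ and $(b,c)\notin Z_s$, it follows that $v(\Phi(x,n))\leq s-E\leq s-\log_pX$.

For each choice of the sign, the map $(x,n)\mapsto p^E(b,c)$ is linear and invertible. So the number of pairs sent into $Z_s$ is $O(\operatorname{area}(Z_s)X^2)+O_s(X)$. This is at most $\epsilon X^2$ when $s$ and then $X$ are large.
\end{proof}

\subsection{Proof of Theorem \ref{thm:formula}}
Let $X$ be the largest integer with $k(X)\leq K$. A newform of level dividing $N$ occurs in $S_k(\Gamma_0(N))$ with multiplicity between $1$ and the number of divisors of $N$. So Lemma \ref{lem:old}(1) gives $\#\calF(K)\asymp X^2$.

Take $e$ large, and then $A$ as in Lemma \ref{lem:count}. For fixed $x$, the integers $n$ with $2(x-n)\equiv1\pmod P$ form one class modulo $P$. So there are $2u(x)/P+O(1)$ old pairs $(x,n)$, and their intervals $(n,n+P]$ are disjoint.

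Each $A$-good pair accounts for a subspace of dimension $mP$ of the $p$-old space, and different good pairs with the same $x$ have disjoint sets of slopes. The $p$-old space has dimension $2m\,u(x)+O(1)$. Hence the number of forms in $\calF(K)$ that belong to no $A$-good pair is at most
\[
mP\cdot O(\eta X^2/P)+O(PX)=O(\eta X^2)
\]
for large $X$. We fix $e$ so large that this is less than $\epsilon\,\#\calF(K)$.

Let $(f,\alpha)$ belong to an $A$-good pair $(x,n)$. Then $\frac{k}{p-1}=x+O(1)$, and Theorem \ref{thm:ghost} gives $n-O(1)\leq\iota(f,\alpha)\leq n+P+O(1)$. Since $P$ is large, Proposition \ref{prop:derivative} applies with $x'=\frac{k}{p-1}$ and $i'=\iota(f,\alpha)$. \qed

\subsection{Proof of Theorem \ref{thm:nonvanishing}}
Choose $e$ and $A$ as above, with $\epsilon/3$ in place of $\epsilon$. If $(f,\alpha)$ belongs to an $A$-good pair $(x,n)$, then Proposition \ref{prop:derivative} gives
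\begin{equation}\label{eq:final}
v\Bigl(\calL(f,\alpha)-\frac{2}{p-1}\Phi(x,n)\Bigr)\geq-C,
\end{equation}
with $C$ independent of $X$. By Step 4 of its proof, $(x,n)$ is one of the pairs considered in Proposition \ref{prop:harmonic}.

At most $mP$ forms belong to each pair, and $P$ is now fixed. So we can choose $s$ such that, after discarding at most $\frac\epsilon3\#\calF(K)$ further forms,
\[
-\log_pX-1\leq v(\Phi(x,n))\leq-\log_pX+s.
\]
For large $X$ the upper bound is less than $-C$. Then \eqref{eq:final} forces $v(\calL(f,\alpha))=v(\Phi(x,n))$.

Finally, for a small enough $\gamma>0$, at most $\frac\epsilon3\#\calF(K)$ forms have weight less than $\gamma K$. For the others, $\log_pk-\log_pX$ is bounded in terms of $\gamma$. This proves the theorem. \qed

\end{document}
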